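\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title[Linking numbers and Anosov flows]{Linking numbers of periodic orbits determine an Anosov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how much of a flow on a closed $3$-manifold can be recovered from the linking numbers of its periodic orbits. For homologically full transitive Anosov flows, we show that any bijection between the null-homologous periodic orbits of two flows which preserves linking numbers is induced by an orbit equivalence. Thus the matrix of linking numbers, with its rows and columns in no particular order, determines both the manifold and the flow. We also obtain a version for all transitive pseudo-Anosov flows, and applications to divergence-free vector fields and to fibred knots.
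\end{abstract}

\maketitle

\section{Introduction}

The periodic orbits of a flow on a $3$-manifold are knots, and the subject of this paper is the information carried by their linking numbers. Coles and Sharp \cite{CS} showed that, for a null-homologous volume-preserving Anosov flow, suitably weighted averages of these numbers converge to the helicity. We show that the linking numbers themselves, with no weights and no knowledge of the periods, determine the manifold and, up to orbit equivalence, the flow.

Let us describe the setting. Throughout, $3$-manifolds are closed, connected and oriented. Let $X^t:M\to M$ be a smooth transitive Anosov flow. Write $\cP$ for the set of its prime periodic orbits, oriented by the flow, and $\cP(0)$ for those which are trivial in $H_1(M,\Q)$. Two distinct orbits $\gamma,\delta\in\cP(0)$ have a linking number $\lk(\gamma,\delta)\in\Q$, and we call the array of these numbers the \emph{linking matrix}. The flow is \emph{homologically full} if each class in $H_1(M,\Z)$ contains a periodic orbit, in which case each contains infinitely many \cite{Sh}. This holds for contact Anosov flows, for null-homologous volume-preserving Anosov flows, and whenever $M$ is a real homology $3$-sphere (see \cite{CS}).

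Several features of a flow are known to be visible in its linking numbers. Their averages were studied by Contreras \cite{Co} and in \cite{CS}, following Arnold's description of helicity as an asymptotic linking number \cite{Ar}. Their signs were related to fibred links by Ghys \cite{Gh} and to contact structures by Marty \cite{Ma}. Simon \cite{Si} showed that a periodic orbit of the modular flow is determined by its linking numbers with the others. In the experimental study of chaos, tables of linking numbers are used to identify an attractor \cite{Gi}. All of this leads one to ask whether the linking matrix is a complete invariant.

Our main result answers this question. By an \emph{orbit equivalence} we mean a homeomorphism which takes orbits to orbits. We allow it to reverse the direction of the flow, since reversing every orbit leaves the linking numbers unchanged. Objects attached to the second of two flows will carry a prime.

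\begin{theorem}\label{main}
Let $X^t:M\to M$ and $Y^t:M'\to M'$ be homologically full transitive Anosov flows on $3$-manifolds. Suppose that $F:\cP(0)\to\cP'(0)$ is a bijection such that
\[
\lk(F\gamma,F\delta)=\lk(\gamma,\delta)\qquad\text{for all }\gamma\ne\delta .
\]
Then there is an orientation-preserving orbit equivalence $M\to M'$ which takes $\gamma$ to $F\gamma$, for every $\gamma\in\cP(0)$.
\end{theorem}

The proof is completed in Section \ref{sec:null}. The converse is clear. On a real homology $3$-sphere we have $\cP(0)=\cP$, and the result takes the following form.

\begin{corollary}\label{spheres}
Two transitive Anosov flows on real homology $3$-spheres are related by an orientation-preserving orbit equivalence if and only if their linking matrices agree after reordering the periodic orbits. Every symmetry of the linking matrix is induced by an orbit equivalence of the flow with itself.
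\end{corollary}

In these statements $F$ is merely a bijection between two countable sets. It is not assumed to respect periods, homotopy classes or any topology, and no relation between $M$ and $M'$ is given in advance. The closest result that we know is due to Barthelm\'e, Frankel and Mann \cite{BFM}, who classify transitive pseudo-Anosov flows on a given manifold by the free homotopy classes of their periodic orbits, together with finitely many signs. There the fundamental group is part of the data, whereas here it is recovered from abelian information. Results of a similar flavour are the classification of irreducible shifts of finite type by ordered cohomology \cite{BH} and, in the analogy between knots and primes \cite{Mc}, the recovery of a number field from its abelian $L$-series \cite{CdS}.

If the periods are also known, we may combine Corollary \ref{spheres} with a theorem of Gogolev and Rodriguez Hertz \cite{GRH} to recover the vector field.

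\begin{corollary}\label{smooth}
Let $X$ and $Y$ be smooth divergence-free vector fields which generate Anosov flows on real homology $3$-spheres of volume one. If some bijection between their periodic orbits preserves linking numbers and least periods, then an orientation- and volume-preserving diffeomorphism takes $X$ to $Y$ or to $-Y$.
\end{corollary}

For flows which are not homologically full, $\cP(0)$ may be empty and we must use combinations of orbits. A \emph{cycle} is a finite sum $s=\sum s_\gamma\gamma$ of elements of $\cP$ with rational coefficients. Two null-homologous cycles with disjoint supports have a well-defined linking number. We say that a bijection $F:\cP\to\cP'$ \emph{preserves linking} if its linear extension maps the null-homologous cycles onto the null-homologous cycles and preserves these numbers. We will deduce Theorem \ref{main} from the next result.

\begin{theorem}\label{general}
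Let $X^t:M\to M$ and $Y^t:M'\to M'$ be transitive Anosov or pseudo-Anosov flows on $3$-manifolds. Every bijection $\cP\to\cP'$ which preserves linking is induced by an orientation-preserving orbit equivalence.
\end{theorem}

The method also applies to the links studied by Birman and Williams \cite{BW}. For a hyperbolic fibred knot $K\subset S^3$, let $\cP_K$ consist of $K$ and the closed orbits of the suspension flow of its pseudo-Anosov monodromy.

\begin{corollary}\label{knots}
Let $K$ and $K'$ be hyperbolic fibred knots in $S^3$. If some bijection $\cP_K\to\cP_{K'}$ takes $K$ to $K'$ and preserves linking numbers, then $K$ and $K'$ are isotopic as unoriented knots.
\end{corollary}

The paper is organised as follows. In Section \ref{sec:hom}, we remove finitely many orbits so that both flows become suspensions of pseudo-Anosov maps and $F$ preserves periods. In Section \ref{sec:pants}, we recall Fried's pairs of pants, which express the number of visits of an orbit to a small disc in homological terms. In Section \ref{sec:homoclinic}, we show that $F$ extends to homoclinic orbits. Section \ref{sec:order} contains the main step: linking numbers record the order in which homoclinic points occur along a stable and an unstable leaf. In Section \ref{sec:proof}, we use this order to build a conjugacy and prove Theorem \ref{general}. In Section \ref{sec:null}, we pass from null-homologous orbits to null-homologous cycles and prove Theorem \ref{main}.

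\section{Periodic orbits and homology}\label{sec:hom}

Homology and cohomology will have rational coefficients unless we say otherwise.

By a \emph{pseudo-Anosov map} we mean a pseudo-Anosov homeomorphism $f:S\to S$, where $S$ is obtained from a closed connected oriented surface $\overline S$ by removing a non-empty finite set of punctures which contains all the singularities. Hyperbolic automorphisms of a punctured torus are allowed. Thus $S$ has a flat structure, with charts in which
\[
f(x,y)=\pm(\lambda x,\lambda^{-1}y)+\text{constant},\qquad\lambda>1.
\]
We will use the following standard facts \cite{FLP}. Periodic points are dense, their number has exponential growth rate $\log\lambda$, and every large integer is a least period. The stable and unstable foliations are minimal and uniquely ergodic.

A family $\cP$ of disjoint oriented knots in $M$ is an \emph{orbit link} if, for some finite $L_0\subset\cP$, the manifold $M\setminus L_0$ is the mapping torus of a pseudo-Anosov map and $\cP\setminus L_0$ is the set of closed orbits of the suspension flow. By adding punctures, we may replace $L_0$ with any larger finite set. The families $\cP_K$ are examples, and the others that we need come from Birkhoff sections.

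\begin{proposition}[Fried \cite{Fr83}, Brunella \cite{Br}]\label{sections}
The periodic orbits of a transitive Anosov or pseudo-Anosov flow on a $3$-manifold form an orbit link, and on $M\setminus L_0$ the given flow and the suspension flow have the same oriented orbits.
\end{proposition}

In Fried's construction for Anosov flows, $L_0$ is made from periodic orbits chosen freely near finitely many points. In this case it may therefore be taken disjoint from any given finite set of orbits.

We also need Fried's description of all the cross sections of a suspension (see \cite{Fr82} and Expos\'e 14 of \cite{FLP}, and also \cite{LMT} for the punctured case).

\begin{proposition}[Fried]\label{cone}
Let $V$ be the mapping torus of a pseudo-Anosov map and let $\mathcal C\subset H_1(V,\R)$ be the closed convex cone generated by the closed orbits. Then $\mathcal C$ has non-empty interior. A primitive integral cohomology class is positive on $\mathcal C\setminus\{0\}$ if and only if it is dual to a connected cross section of the flow. The first return map to such a section is a pseudo-Anosov map.
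\end{proposition}

The definition of a bijection which preserves linking makes sense for orbit links. Write $\m_\beta$ for the positively oriented meridian of $\beta\in\cP$. Sections \ref{sec:hom}--\ref{sec:proof} are devoted to the following result.

\begin{theorem}\label{links}
Let $\cP$ and $\cP'$ be orbit links in $M$ and $M'$, and let $F:\cP\to\cP'$ be a bijection which preserves linking. Let $L\subset\cP$ be a finite set containing $L_0\cup F^{-1}(L_0')$. After possibly reversing the flow in $M'$ and all the knots of $\cP'$, there is an orientation-preserving homeomorphism
\[
\Psi:M\setminus L\to M'\setminus F(L)
\]
which takes oriented orbits to oriented orbits, takes $\delta$ to $F\delta$ for $\delta\in\cP\setminus L$, and takes $\m_\beta$ to $\m_{F\beta}$ for $\beta\in L$.
\end{theorem}

Fix $F$ and $L$ as in the theorem. The letter $E$ will denote a finite set with $L\subset E\subset\cP$. By Proposition \ref{cone}, the orbits outside $E$ span $H_1(M\setminus E)$.

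\begin{lemma}\label{iso}
There is an isomorphism $F_*:H_1(M\setminus E)\to H_1(M'\setminus F(E))$ such that $F_*[\delta]=[F\delta]$ for $\delta\notin E$ and $F_*\m_\beta=\m_{F\beta}$ for $\beta\in E$.
\end{lemma}

\begin{proof}
Let $Z_E$ be the space of null-homologous cycles supported in $E$. The kernel of $H_1(M\setminus E)\to H_1(M)$ is spanned by the meridians. A combination $\sum t_\beta\m_\beta$ vanishes exactly when the $t_\beta$ are the intersection numbers of a class in $H_2(M)$ with the knots $\beta$. By Poincar\'e duality, this means that $\sum t_\beta r_\beta=0$ for all $r\in Z_E$. So the kernel is the dual space of $Z_E$, with $\m_\beta$ corresponding to the functional $r\mapsto r_\beta$.

If a cycle $s$ disjoint from $E$ bounds a chain $C$ in $M$, then $[s]=\sum(C\cdot\beta)\m_\beta$, which corresponds to $r\mapsto\lk(s,r)$. Hence $[s]=0$ in $H_1(M\setminus E)$ if and only if $s$ is null-homologous in $M$ and has linking number zero with all of $Z_E$. This condition is preserved by $F$ and $F^{-1}$, so $F_*$ is a well-defined isomorphism. On the kernel, it is the map induced by $F:Z_E\to Z'_{F(E)}$, and so it matches the meridians.
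\end{proof}

A \emph{test class} is a linear functional $u$ on $H_1(M\setminus E)$, for some $E$. We write $u(\delta)$ for its value on an orbit $\delta\notin E$. Lemma \ref{iso} gives a correspondence $u\mapsto F_*u$ between the test classes of the two links, with
\[
(F_*u)(F\delta)=u(\delta),\qquad (F_*u)(\m_{F\beta})=u(\m_\beta).
\]

The next lemma will be used at the end of the proof. Let $T_\beta$ be the boundary of a thin tubular neighbourhood of $\beta$.

\begin{lemma}\label{peripheral}
If the orbits in $E\setminus L$ span $H_1(M\setminus L)$, then the natural map $\bigoplus_{\beta\in L}H_1(T_\beta)\to H_1(M\setminus E)$ is injective.
\end{lemma}

\begin{proof}
Let $V$ be the compact exterior of $L$. An element of the kernel bounds a chain $C$ in $V$ which misses $E\setminus L$. The class of $C$ in $H_2(V,\partial V)\cong H^1(V)$ vanishes on a spanning set of $H_1(V)$. So this class is zero, and therefore so is its boundary in $H_1(\partial V)$.
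\end{proof}

We identify a closed orbit of a suspension with the corresponding finite orbit of the map, so that its \emph{period} is its number of points.

\begin{lemma}\label{periods}
The flows on $M\setminus L$ and $M'\setminus F(L)$ have cross sections $S$ and $S'$, with pseudo-Anosov return maps $f$ and $f'$, such that $\delta$ and $F\delta$ have the same period for every $\delta\notin L$. In particular, $\lambda=\lambda'$.
\end{lemma}

\begin{proof}
Let $S$ be a fibre of $M\setminus L$ and let $u_0$ be its dual class, so that $u_0(\delta)$ is the period of $\delta$. Since $F_*\mathcal C=\mathcal C'$, the rational class $F_*u_0$ is positive on $\mathcal C'\setminus\{0\}$. By Proposition \ref{cone}, it equals $tu_0'$, where $t>0$ and $u_0'$ is dual to a connected cross section $S'$. The period of $\delta$ is then $t$ times that of $F\delta$. All large integers occur as periods on both sides, so $t$ and $1/t$ are integers and $t=1$. The two maps therefore have the same growth rate of periodic points.
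\end{proof}

We keep $S$, $S'$, $u_0$ and $u_0'=F_*u_0$ fixed until the end of the proof of Theorem \ref{links}.

\section{Pairs of pants}\label{sec:pants}

The construction in this section is due to Fried \cite{Fr83}. It has since been used in the study of surgeries and linking numbers in, for example, \cite{DS} and \cite{Ma}. We give the details because we need to know exactly what it counts.

A \emph{box} is an open rectangle $R\subset S$ with sides along the foliations, which we identify with a rectangle in $\R^2$. If $q$ and $f^nq$ lie in $R$, then $f^n$ agrees near $q$ with an affine map $A$. By analytic continuation, $f^n=A$ on the whole convex set $R\cap A^{-1}R$.

\begin{lemma}\label{pants}
Let $a,b,c,d$ be points of a box $R$ such that $a,c,b,d$ are the consecutive vertices of a strictly convex quadrilateral. Suppose that $f^ma=a$ and $f^nb=b$, and that the affine maps $A$ and $B$ given by $f^m$ near $a$ and $f^n$ near $b$ satisfy $Ac=d$ and $Bd=c$. Let $\gamma_a$, $\gamma_b$ and $\gamma_c$ be the cycles traced by $a$, $b$ and $c$ in times $m$, $n$ and $m+n$. Then there are an open disc $Q\subset R$ and a test class $u$, defined off $L$ and the orbits of $a$, $b$ and $c$, such that
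\begin{enumerate}
\item[(i)] $Q$ has vertices $a,c,b,d$, its sides are as $C^1$-close as we wish to straight segments and contain no other periodic points, and $A$ maps the side $ac$ onto the side $ad$;
\item[(ii)] $u(\delta)=\#(\delta\cap Q)$ for every orbit $\delta$ on which $u$ is defined;
\item[(iii)] $\sum_\beta u(\m_\beta)\beta=\pm(\gamma_a+\gamma_b-\gamma_c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are only countably many periodic points. So we can choose nearly straight arcs $\sigma$ from $a$ to $c$ and $\tau$ from $b$ to $d$ which contain none apart from their ends. Then $f^m\sigma=A\sigma$ runs from $a$ to $d$ and $f^n\tau=B\tau$ runs from $b$ to $c$. Let $Q$ be the disc with boundary $\sigma-B\tau+\tau-A\sigma$.

The strips swept out by flowing $\sigma$ for time $m$ and $\tau$ for time $n$ have total boundary $\partial Q+\gamma_c-\gamma_a-\gamma_b$. Subtracting them from $Q$ gives a chain in $M\setminus L$ with boundary $\gamma_a+\gamma_b-\gamma_c$. Any other closed orbit misses the strips and crosses $Q$ always in the same direction. Let $u$ be intersection with this chain, with the appropriate sign.
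\end{proof}

We call $Q$ a \emph{counting disc} and $u$ its class.

\begin{corollary}\label{discs}
Every neighbourhood of a point $q\in S$ contains a counting disc which contains $q$. Its vertices may be chosen off any given finite set of orbits, with $a$ and $b$ in any given dense set of periodic points.
\end{corollary}

\begin{proof}
In a small box about $q$, choose periodic points $a=(x_a,y_a)$ and $b=(x_b,y_b)$ in opposite open quadrants at $q$. Let $m$ and $n$ be large multiples of their periods, let $c$ be the fixed point of $BA$ and put $d=Ac$. As $m,n\to\infty$, the points $c$ and $d$ tend to $(x_a,y_b)$ and $(x_b,y_a)$. These limits lie on the leaves of $a$ and are different from $a$, so they are not periodic. Hence $c$ and $d$ eventually avoid any given finite set of orbits, and Lemma \ref{pants} applies.
\end{proof}

\section{Homoclinic orbits}\label{sec:homoclinic}

\subsection{Closing a homoclinic orbit}
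Fix an orbit $\gamma\notin L$, of period $p$, and a point $o\in\gamma$. Put $g=f^p$ and $\Lambda=\lambda^p$. In a box $R$ centred at $o$, we have
\[
g(x,y)=\kappa(\Lambda x,\Lambda^{-1}y),\qquad\kappa=\pm1.
\]
We say that $\gamma$ is \emph{untwisted} if $\kappa=1$. The coordinate axes extend to isometric parametrisations $x\mapsto W^u(x)$ and $y\mapsto W^s(y)$ of the unstable and stable leaves of $o$ by $\R$.

An orbit $z\ne\gamma$ is \emph{homoclinic} if it is asymptotic to $\gamma$ in both directions. It is described by a \emph{triple} $(x,y,k)$, where $x,y\neq0$, $0\le k<p$ and
\[
W^u(x)\in z,\qquad f^kW^u(x)=W^s(y).
\]
The integer $k$ is determined by $z$, and $(x,y)$ is determined up to iteration of the map $(x,y)\mapsto\kappa(\Lambda x,\Lambda^{-1}y)$.

Put $x_i=(\kappa\Lambda)^{-i}x$ and $y_j=(\kappa\Lambda)^{-j}y$. Let $i$ and $j$ be large, and write $N=i+j$ and $n=k+Np$. Then $f^n$ takes $(x_i,0)\in R$ to $(0,y_j)\in R$, and it is given there by the affine map
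\begin{equation}\label{B}
B(v,w)=\big(\epsilon\lambda^n(v-x_i),\ y_j+\epsilon\lambda^{-n}w\big).
\end{equation}
Here $\epsilon=\epsilon_0\kappa^N$, where the sign $\epsilon_0$ depends only on the triple. The fixed point of $B$ is
\begin{equation}\label{points}
\theta_N\,(x_i,y_j),\qquad\text{where }\theta_N=(1-\epsilon\lambda^{-n})^{-1}.
\end{equation}
Its orbit depends only on $z$ and $N$. We denote it by $\delta_N(z)$ and call it a \emph{closing orbit} of $z$.

For large $N$, this is the unique orbit of period $k+Np$ which follows $z$ once and otherwise stays near $\gamma$. It is untwisted exactly when $\epsilon=1$. Its points in a sufficiently small neighbourhood of $o$, which does not depend on $N$, are all of the form \eqref{points} with $i+j=N$.

We call a test class $u$ \emph{reduced} if it is defined on $\gamma$ and $u(\gamma)=0$. Suppose that such a class is defined on $M\setminus E$, and choose a tubular neighbourhood of $\gamma$ disjoint from $E$. Both ends of $z$ lie in this neighbourhood, so $z$ has a class in $H_1(M\setminus E)/\Q[\gamma]$ and $u(z)$ makes sense. We have
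\begin{equation}\label{stable}
u(\delta_N(z))=u(z)\quad\text{for all large }N.
\end{equation}
In particular, if $u$ is the class of a counting disc $Q$ whose closure misses $\gamma$, then
\begin{equation}\label{count}
\#(z\cap Q)\le u(z)\le\#(z\cap\overline Q).
\end{equation}

\begin{lemma}\label{independent}
Let $z,z_1,\ldots,z_r$ be homoclinic orbits, not necessarily distinct. If $u(z)=\sum_iu(z_i)$ for every reduced test class $u$, then $r=1$ and $z_1=z$.
\end{lemma}

\begin{proof}
If $z_i\ne z$, take a counting disc about a point of $z_i$ whose closure misses the closed set $z\cup\gamma$. Its class contradicts the hypothesis, by \eqref{count}. So every $z_i$ equals $z$. A small counting disc about a point of $z$ now gives $r=1$.
\end{proof}

Let $U$ be a union of small boxes about the points of $\gamma$. We choose them so that an orbit which stays in $\overline U$ for all positive, or all negative, times is asymptotic to $\gamma$ in that direction.

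\begin{lemma}\label{compact}
Let $\zeta_N$ be closed orbits whose periods tend to infinity and which have a bounded number of points outside $U$. After passing to a subsequence, there are homoclinic orbits $z_1,\ldots,z_r$, with $r\ge1$, such that every reduced test class $u$ satisfies
\[
u(\zeta_N)=\sum_{i=1}^ru(z_i)\quad\text{for all large }N.
\]
If $r=1$, then $\zeta_N$ is a closing orbit of $z_1$ for large $N$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which the number of points outside $U$ is constant, and each time gap between consecutive such points is either constant or tends to infinity. There is at least one long gap, and the long gaps divide these points into $r\ge1$ clusters. We may suppose that the first point of each cluster converges in $\overline S$. Its limit lies outside $U$, and the orbit of the limit lies in $\overline U$ at all large positive and negative times. So it is a homoclinic orbit $z_i$.

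Given a tubular neighbourhood of $\gamma$, each long gap lies inside it apart from a bounded time at either end. The remaining parts of $\zeta_N$ converge to segments of the $z_i$. This gives the formula. The last statement follows from the uniqueness of closing orbits.
\end{proof}

\subsection{Extending $F$}
Put $\gamma'=F\gamma$, which also has period $p$, and fix a point $o'\in\gamma'$.

\begin{proposition}\label{extend}
There is a bijection $z\mapsto z'$ from the homoclinic orbits of $\gamma$ to those of $\gamma'$ such that $z$ and $z'$ have the same integer $k$ and
\[
F\delta_N(z)=\delta_N(z')\quad\text{for all large }N.
\]
\end{proposition}

\begin{proof}
Choose a counting disc $Q'$ about $o'$, with class $u'$ defined on $\gamma'$. We take it so small that $Q',f'Q',\ldots,f'^{\,p-1}Q'$ are disjoint and lie in $U'$. The test class $v'=u_0'-pu'$ counts the points of an orbit which lie outside these $p$ discs. So it is reduced, and it is an upper bound for the number of points outside $U'$.

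Write $v'=F_*v$ and $\zeta_N=F\delta_N(z)$. Then $v$ is reduced, and $v'(\zeta_N)=v(\delta_N(z))$ is eventually constant by \eqref{stable}. Thus Lemma \ref{compact} applies to any subsequence of $\zeta_N$. It gives homoclinic orbits $z_1',\ldots,z_r'$ of $\gamma'$ with
\[
u(z)=\sum_{i=1}^r(F_*u)(z_i')\quad\text{for all reduced }u.
\]
The same argument, applied to $F^{-1}$, expresses each $z_i'$ as a non-empty sum of homoclinic orbits of $\gamma$. By Lemma \ref{independent}, there is only one term altogether, so $r=1$. By the same lemma, $z'=z_1'$ does not depend on the subsequence, and $z\mapsto z'$ is a bijection.

It follows that $\zeta_N$ is a closing orbit of $z'$ for all large $N$. Since its period is $k+Np$, the orbit $z'$ has the same integer $k$ and $\zeta_N=\delta_N(z')$.
\end{proof}

\begin{corollary}\label{untwisted}
We may choose $\gamma$ so that $\gamma$ and $F\gamma$ are both untwisted.
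\end{corollary}

\begin{proof}
If an orbit is twisted, then the closing orbits of any of its homoclinic orbits are alternately twisted and untwisted. So there is an untwisted orbit $\gamma_0$. It has a homoclinic orbit $z$ with $\epsilon_0=1$, for example one which follows a given homoclinic orbit twice. All the $\delta_N(z)$ are then untwisted. If $F\gamma_0$ is untwisted, take $\gamma=\gamma_0$. Otherwise $F\delta_N(z)=\delta_N(z')$ is untwisted for every second large $N$, and we take $\gamma$ to be one of these $\delta_N(z)$.
\end{proof}

\section{Linking and the order of homoclinic points}\label{sec:order}

From now on, $\gamma$ and $\gamma'$ are untwisted. The signs of $x$ and $y$ in a triple then depend only on the homoclinic orbit, and we call this pair of signs its \emph{quadrant}. Put
\[
\xi_z=\log_\Lambda|x|,\qquad\eta_z=\log_\Lambda|y|.
\]
The pair $(\xi_z,\eta_z)$ is defined up to adding integer multiples of $(1,-1)$. Distinct homoclinic orbits $z,w$ in the same quadrant have $\xi_w-\xi_z\notin\Z$ and $\eta_w-\eta_z\notin\Z$. For such a pair, we define
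\[
\Delta(z,w)=\lfloor\xi_w-\xi_z\rfloor+\lfloor\eta_w-\eta_z\rfloor+1.
\]

The next lemma reads off $\Delta$ from the pair of pants bounded by $\gamma$ and two consecutive closing orbits. It says that this surface meets another closing orbit exactly when the latter passes closer to $\gamma$.

\begin{lemma}\label{staircase}
Let $z$ be a homoclinic orbit. For large $N$, there are test classes $u_N$, defined off $L\cup\{\gamma,\delta_N(z),\delta_{N+1}(z)\}$, with the following properties.
\begin{enumerate}
\item[(i)] $\sum_\beta u_N(\m_\beta)\beta=\pm(\gamma+\delta_N(z)-\delta_{N+1}(z))$.
\item[(ii)] For each orbit $\delta\notin L\cup\{\gamma\}$, we have $u_N(\delta)=0$ when $N$ is large.
\item[(iii)] Let $w\neq z$ be a homoclinic orbit and let $e\in\Z$. When $N$ is large, $u_N(\delta_{N+e}(w))$ equals $1$ if $w$ is in the same quadrant as $z$ and $e>\Delta(z,w)$, and equals $0$ otherwise.
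\end{enumerate}
\end{lemma}

\begin{proof}
By reflecting the coordinates, we may suppose that $z$ has a triple $(x,y,k)$ with $x,y>0$. Write $N=i+j$ with $|i-j|\le1$ and put
\[
a=o,\quad b=\theta_N(x_i,y_j),\quad c=\theta_{N+1}(x_{i+1},y_j),\quad d=\theta_{N+1}(x_i,y_{j+1}).
\]
Then $b\in\delta_N(z)$ and $c,d\in\delta_{N+1}(z)$. We have $gc=d$, and substitution in \eqref{B} gives $Bd=c$.

Rescale the two coordinates by dividing by $x_i$ and $y_j$, which does not alter the formula for $g$. As $N\to\infty$, the points $a,c,b,d$ now tend to
\[
(0,0),\quad(\Lambda^{-1},1),\quad(1,1),\quad(1,\Lambda^{-1}),
\]
the vertices of a strictly convex quadrilateral. Lemma \ref{pants} gives a counting disc $Q_N$ and its class $u_N$, and we may arrange that the rescaled sides tend to straight segments. This gives (i). In the original coordinates $Q_N$ shrinks to $o$, which gives (ii).

For (iii), regard $g$ as a linear map of the rescaled plane. It takes one side of $Q_N$ at the origin onto the other. So the discs $g^lQ_N$, $l\in\Z$, fit together without overlapping, and fill the part of the positive quadrant lying below the images of the two sides at $b$. This region converges to the staircase
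\[
\Sigma=\bigcup_{l\in\Z}g^l\big((0,1)^2\big).
\]
By \eqref{points}, the points of $\delta_{N+e}(w)$ near $o$ form a long segment of a single $g$-orbit. If $w$ is in a different quadrant, they miss $Q_N$. If it is in the same quadrant, they converge after rescaling to the points
\[
\big(\Lambda^{\xi_w-\xi_z-s},\ \Lambda^{\eta_w-\eta_z-t}\big),\qquad s,t\in\Z,\quad s+t=e.
\]
These do not lie on the boundary of $\Sigma$. Hence, for large $N$, the disc $Q_N$ contains exactly one point of $\delta_{N+e}(w)$ if one of these limits lies in $(0,1)^2$, and none otherwise. The first case occurs when we can choose $s>\xi_w-\xi_z$ and $t>\eta_w-\eta_z$ with $s+t=e$, that is, when $e\ge\Delta(z,w)+1$.
\end{proof}

\begin{proposition}\label{Delta}
Two distinct homoclinic orbits $z,w$ of $\gamma$ are in the same quadrant if and only if $z',w'$ are, and then $\Delta(z',w')=\Delta(z,w)$.
\end{proposition}

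\begin{proof}
Let $u_N$ and $u_N'$ be the classes given by Lemma \ref{staircase} for $z$ and $z'$. By (i) and Proposition \ref{extend}, we can choose a sign so that $F_*u_N\pm u_N'$ vanishes on all meridians. This class therefore comes from $H^1(M')$. Fix finitely many orbits outside $F(L)\cup\{\gamma'\}$ which span $H_1(M')$. By (ii), both $F_*u_N$ and $u_N'$ vanish on them when $N$ is large, and so $F_*u_N=\pm u_N'$. Thus, for each $e$ and all large $N$,
\[
u_N(\delta_{N+e}(w))=\pm u_N'(\delta_{N+e}(w')).
\]
The result now follows from (iii).
\end{proof}

The function $\Delta$ mixes the order along the unstable leaf with the order along the stable leaf. To separate them, we use an elementary lemma, whose proof is the forcing argument from Gallai's theory of transitive orientations \cite{Ga}. We order $\R^2$ by saying that one point is below another if both of its coordinates are smaller.

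\begin{lemma}\label{order}
Let $D$ and $D'$ be dense subsets of $(0,1)^2$, in each of which no two points have the same first or the same second coordinate. Let $G:D\to D'$ be an order isomorphism. After possibly exchanging the coordinates of $D'$, the map $G$ is the restriction of a product of two increasing homeomorphisms of $(0,1)$.
\end{lemma}

\begin{proof}
Consider pairs $(z,w)$ in $D$ with $z$ to the north-west of $w$. The images are incomparable, and we call the pair \emph{direct} if $Gz$ is to the north-west of $Gw$.

Suppose that $w_1$ and $w_2$ are comparable and both lie to the south-east of $z$. Then $Gw_1$ and $Gw_2$ are comparable, so they cannot lie on opposite sides of $Gz$. Hence $(z,w_1)$ is direct if and only if $(z,w_2)$ is. By density, any two points to the south-east of $z$ have a common upper bound to the south-east of $z$. So directness does not depend on $w$ when $z$ is fixed. In the same way, it does not depend on $z$ when $w$ is fixed.

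Given two pairs $(z_1,w_1)$ and $(z_2,w_2)$, choose $z$ to the north-west of both $z_1$ and $z_2$. The chain $(z_1,w_1)$, $(z,w_1)$, $(z,w_2)$, $(z_2,w_2)$ shows that either all pairs are direct or none is. Exchanging the coordinates if necessary, we may suppose that all are. Then $G$ preserves the order of each coordinate, and density completes the proof.
\end{proof}

By Proposition \ref{Delta}, we may choose the directions of the axes at $o'$ so that $z\mapsto z'$ matches the two \emph{positive} quadrants, where $x,y>0$.

\begin{proposition}\label{rays}
After possibly reversing the flow in $M'$ and all the knots of $\cP'$, there are constants $c_u,c_s>0$ with the following property. For $x,y>0$, the triple $(x,y,k)$ describes a homoclinic orbit $z$ of $\gamma$ if and only if $(c_ux,c_sy,k)$ describes a homoclinic orbit of $\gamma'$, and this orbit is $z'$.
\end{proposition}

\begin{proof}
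We first record a consequence of unique ergodicity. For a bounded interval $I\subset(0,\infty)$, there is a constant $C>0$, independent of $I$, such that
\begin{equation}\label{equi}
\#\big(W^u(I)\cap W^s((0,t))\big)\sim C|I|t,\qquad\text{as }t\to\infty.
\end{equation}
The same holds with the two leaves exchanged. In particular, $g^lW^u(I)$ meets any given interval of the stable leaf for large $l$. So the points $(\xi_z,\eta_z)$, for $z$ in the positive quadrant, are dense modulo $\Z^2$.

Fix one such orbit $z_0$, and translate the logarithmic coordinates so that $z_0$ and $z_0'$ are both represented by $(0,0)$. Any other $z$ in the positive quadrant is represented by $(\alpha_z+i,\beta_z+j)$, where $(\alpha_z,\beta_z)\in(0,1)^2$ and $i,j$ are integers with $i+j+1=\Delta(z_0,z)$. For two such orbits,
\[
\Delta(z,w)-\Delta(z_0,w)+\Delta(z_0,z)=\lfloor\alpha_w-\alpha_z\rfloor+\lfloor\beta_w-\beta_z\rfloor+1.
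\]
The right-hand side equals $1$ exactly when $(\alpha_z,\beta_z)$ is below $(\alpha_w,\beta_w)$. By Proposition \ref{Delta}, the map $(\alpha_z,\beta_z)\mapsto(\alpha_{z'},\beta_{z'})$ therefore satisfies the hypotheses of Lemma \ref{order}.

Reversing the flow in $M'$ replaces $f'$ by its inverse and a triple $(x,y,k)$ by $(y,x,k)$. It does not affect the hypothesis on $F$, the periods or the closing orbits. So we may suppose that no exchange of coordinates is needed. Extend the two homeomorphisms of $(0,1)$ to homeomorphisms of $\R$ which commute with integer translations. Since $i+j$ is the same for $z$ and $z'$, their product takes the coordinates of $z$ to coordinates of $z'$. Returning to $x$ and $y$, we obtain increasing homeomorphisms $h_u,h_s$ of $(0,\infty)$ such that $z\mapsto z'$ is given on triples by
\[
(x,y,k)\mapsto(h_u(x),h_s(y),k).
\]

It remains to show that $h_u$ and $h_s$ are linear. The left-hand side of \eqref{equi} counts the triples with $k=0$, $x\in I$ and $y<t$. Hence
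\[
C|I|t\sim C'|h_u(I)|\,h_s(t),\qquad\text{as }t\to\infty.
\]
So $|h_u(I)|/|I|$ does not depend on $I$, and $h_u$ is linear. The same argument applies to $h_s$.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{sec:proof}

We now pass from the homoclinic points to the whole surface.

\begin{lemma}\label{conjugacy}
There is a homeomorphism $\Phi:\overline S\to\overline{S'}$ such that $\Phi f=f'\Phi$, $\Phi(\gamma)=\gamma'$ and $\Phi(z)=z'$ for every homoclinic orbit $z$ in the positive quadrant.
\end{lemma}

\begin{proof}
Let $W^u_+$ be the union of the $p$ rays $f^iW^u((0,\infty))$, and define $W^s_+$ in the same way. Define maps on these two sets by
\[
\Phi^u(f^iW^u(x))=f'^{\,i}W'^u(c_ux),\qquad\Phi^s(f^iW^s(y))=f'^{\,i}W'^s(c_sy).
\]
Since $\lambda=\lambda'$, they are well defined and multiply lengths along the rays by $c_u$ and $c_s$, respectively. By Proposition \ref{rays}, they agree on the dense set $\Omega=W^u_+\cap W^s_+$, where they define a bijection $\Phi:\Omega\to\Omega'$ with $\Phi f=f'\Phi$.

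Let $q_1,q_2\in\Omega$ lie in a box disjoint from $\gamma$. The horizontal segment of the box through $q_1$ lies in $W^u_+$ and the vertical segment through $q_2$ lies in $W^s_+$. So they meet at a point of $\Omega$. Passing through this point, we see that
\[
d(\Phi q_1,\Phi q_2)\le(c_u+c_s)\,d(q_1,q_2),
\]
where the distance on the right is the Euclidean distance in the box. Thus $\Phi$ extends to $S\setminus\gamma$ as a locally Lipschitz map, with a uniform constant. The completion of $S\setminus\gamma$ in its path metric is $\overline S$, so $\Phi$ extends continuously to $\overline S$. The same is true of its inverse, and the remaining assertions follow by continuity.
\end{proof}

\begin{lemma}\label{induces}
We have $\Phi(\delta)=F\delta$ for every $\delta\in\cP\setminus L$, and $\Phi(S)=S'$.
\end{lemma}

\begin{proof}
Suppose that $\Phi(\delta)\ne F\delta$, so that $\delta\ne\gamma$. Take a counting disc $Q'$ about a point of $F\delta$, whose closure misses $\Phi(\delta)\cup\gamma'$ and whose class $u'$ is defined on $F\delta$. Write $u'=F_*u$. Then $u$ is reduced and $u(\delta)\ge1$.

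Fix an orbit in $W^u_+$ which is forward asymptotic to $\delta$, and an orbit in $W^s_+$ which is backward asymptotic to $\delta$. For large even $j$, there is a homoclinic orbit $z_j$ in the positive quadrant which follows the first of these, goes $j$ times round $\delta$, and then follows the second. We have $u(z_j)=ju(\delta)+O(1)$, which tends to infinity. On the other hand, by Proposition \ref{extend}, \eqref{stable} and \eqref{count},
\[
u(z_j)=u'(z_j')\le\#(z_j'\cap\overline{Q'})=\#\big(z_j\cap\Phi^{-1}(\overline{Q'})\big).
\]
This is bounded, because $z_j$ has a bounded number of points outside any fixed neighbourhood of $\gamma\cup\delta$. The contradiction proves the first statement.

So $\Phi$ maps the periodic points in $S$ onto those in $S'$. The remaining periodic points are the punctures, and $\Phi$ must match these too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{links}]
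Let $\Psi:M\setminus L\to M'\setminus F(L)$ be the suspension of $\Phi$. It takes oriented orbits to oriented orbits, and $\delta$ to $F\delta$. Since the closed orbits span, it induces $F_*$ on $H_1(M\setminus E)$ for every $E$.

For $\beta\in L$, the map $\Psi$ takes the end of $M\setminus L$ at $\beta$ to an end of $M'\setminus F(L)$. So it takes $\m_\beta$ to a class on one of the boundary tori. By Lemma \ref{iso}, this class is homologous to $\m_{F\beta}$ in $M'\setminus F(E)$ for every $E$. By Lemma \ref{peripheral}, it lies on $T_{F\beta}$ and equals $\m_{F\beta}$.

Finally, apply the same argument with $L\cup\{\delta\}$ in place of $L$, for any $\delta\notin L$. We find that $\Psi$ respects the orientations of both $\delta$ and its meridian. So it preserves orientation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{knots}]
Apply Theorem \ref{links} with $K\in L$. A homeomorphism of link complements which preserves meridians is properly isotopic to one which extends over the links. We obtain an orientation-preserving homeomorphism of $S^3$ which takes $K$ to $K'$.
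\end{proof}

To extend the orbit equivalence across $L$, we use the orbit space. For an Anosov or pseudo-Anosov flow, the set of orbits of the lifted flow on the universal cover $\widetilde M$ is a plane $\mathcal O$. It carries stable and unstable foliations and an action of $\pi_1(M)$.

\begin{proposition}[Barbot \cite{Ba}; see \cite{BFM,BM} for pseudo-Anosov flows]\label{barbot}
Suppose that a homeomorphism $\mathcal O\to\mathcal O'$ preserves the stable and unstable foliations and is equivariant with respect to an isomorphism $\pi_1(M)\to\pi_1(M')$. Then it is induced by a lift of an orbit equivalence $M\to M'$ which preserves the direction of the flow.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{general}]
By Proposition \ref{sections}, we may apply Theorem \ref{links}, after reversing $Y^t$ if necessary. The group $\pi_1(M)$ is the quotient of $\pi_1(M\setminus L)$ by the normal closure of the meridians. Hence $\Psi$ induces an isomorphism $\pi_1(M)\to\pi_1(M')$, and lifts to an equivariant homeomorphism between the complements of the lifted links in $\widetilde M$ and $\widetilde M'$.

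Passing to orbits, we obtain an equivariant homeomorphism between $\mathcal O$ and $\mathcal O'$, each with an infinite closed discrete set removed. It preserves the two foliations, since $\Phi$ does. The removed points are the isolated ends, so the homeomorphism extends over them. It takes points over $\beta$ to points over $F\beta$, since $\Psi$ matches their meridians.

Proposition \ref{barbot} now gives an orbit equivalence which induces $F$. It agrees with $\Psi$ on the orbit space and preserves the direction of the flow, so it preserves orientation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{smooth}]
Volume-preserving Anosov flows are transitive. By Theorem \ref{general}, after possibly replacing $Y$ with $-Y$, there is an orientation-preserving orbit equivalence which preserves the direction of the flow and all the periods. By the Liv\v sic theorem, it can be moved along the orbits to a conjugacy (see Chapter 19 of \cite{KH}). Gogolev and Rodriguez Hertz \cite{GRH} show that a conjugacy between smooth volume-preserving Anosov flows on $3$-manifolds is a smooth diffeomorphism, unless the flows are constant-roof suspensions. There are no suspensions on a real homology sphere. By ergodicity, the diffeomorphism takes one normalised volume to the other.
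\end{proof}

\section{Null-homologous orbits}\label{sec:null}

In this section, $X^t$, $Y^t$ and $F:\cP(0)\to\cP'(0)$ are as in Theorem \ref{main}. In view of Theorem \ref{general}, it suffices to prove the following.

\begin{proposition}\label{null}
The map $F$ extends to a bijection $\cP\to\cP'$ which preserves linking.
\end{proposition}

Let $Z$ be the space of null-homologous cycles and let $Z_+$ be the cone of those with non-negative coefficients. Every homology class contains infinitely many orbits. So each element of $Z$ is a difference of elements of $Z_+$, obtained by adding orbits from outside any given finite set. We identify a periodic orbit with the measure $dt$ along it, so that elements of $Z_+$ are invariant measures. Limits of measures are taken in the weak$^*$ topology.

\begin{lemma}\label{approximate}
For every non-zero $s\in Z_+$, there are $\zeta_N\in\cP(0)$ and $t_N>0$ such that $\zeta_N/t_N\to s$. For any such sequence, and any $r\in Z$ disjoint from $s$, we have $\lk(r,\zeta_N)/t_N\to\lk(r,s)$.
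\end{lemma}

\begin{proof}
Use a Markov partition to code the periodic orbits by loops in a strongly connected graph, in such a way that their homology classes are additive over the edges. The classes of the loops at a fixed vertex form a semigroup in $H_1(M,\Z)$ modulo torsion. Since the flow is homologically full, this semigroup lies in no closed half-space, and so it is a group. Hence there is a loop of class zero which meets a coding of each orbit of $s$. Insert $Ns_\delta$ circuits of each such orbit $\delta$ into this loop, where $N$ is large and suitably divisible. The resulting prime orbits have the required property.

On null-homologous cycles disjoint from $r$, the function $\lk(r,\cdot)$ is given by integrating a closed $1$-form $\omega$. We may choose $\omega$ to extend smoothly to the manifold obtained by blowing up the support of $r$. The vector field $X$ also extends, so $\omega(X)$ is bounded. It is continuous away from the support of $r$, which has $s$-measure zero, and the limit follows.
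\end{proof}

In particular, the orbits in $\cP(0)$ are dense. By the observation after Proposition \ref{sections}, every orbit of the flow meets the interior of some Birkhoff section. So Corollary \ref{discs} provides arbitrarily small counting discs about a point of any given orbit, with $a$ and $b$ on null-homologous orbits. The orbit of $c$ is then null-homologous too, and all three orbits may be chosen outside a given finite set. We call such discs \emph{admissible}. By the proof of Lemma \ref{pants}, an admissible disc $Q$ comes with an integral cycle $r$, supported in $\cP(0)$, such that
\begin{equation}\label{admissible}
\lk(r,s)=\sum_\delta s_\delta\,\#(\delta\cap Q)\qquad\text{for all }s\in Z\text{ disjoint from }r.
\end{equation}
It follows that an element of $Z$ is determined by its linking numbers with all but finitely many orbits in $\cP(0)$.

\begin{lemma}\label{limit}
Let $s\in Z_+$ be a non-zero integral cycle which is trivial in $H_1(M,\Z)$, and let $\zeta_N/t_N\to s$ as in Lemma \ref{approximate}. Then $F\zeta_N/t_N$ converges to an integral cycle $s'\in Z_+'$. Furthermore,
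\begin{equation}\label{pairing}
\lk(F\beta,s')=\lk(\beta,s)
\end{equation}
whenever $\beta\in\cP(0)$ is disjoint from $s$ and $F\beta$ is disjoint from $s'$.
\end{lemma}

\begin{proof}
Let $Q'$ be an admissible disc in $M'$ whose cycle $r'$ is such that $F^{-1}r'$ is disjoint from $s$. By \eqref{admissible} and Lemma \ref{approximate},
\[
\frac{\#(F\zeta_N\cap Q')}{t_N}=\frac{\lk(F^{-1}r',\zeta_N)}{t_N}\longrightarrow\lk(F^{-1}r',s).
\]
The limit is an integer, since $s$ bounds an integral chain. By compactness, finitely many such discs meet every orbit segment of some fixed length. So the measures $F\zeta_N/t_N$ have bounded mass.

Let $\mu$ be a limit of a subsequence, and let $\mu^\perp$ be the measure that it induces on transversals. Then
\[
\mu^\perp(Q')\le\lk(F^{-1}r',s)\le\mu^\perp(\overline{Q'}).
\]
If $Q'$ meets the support of $\mu$, then the integer in the middle is at least $1$. Shrinking $Q'$, we see that every orbit in the support carries an atom of $\mu^\perp$ of mass at least $1$. Since $\mu$ is finite, it is a finite combination of periodic orbits, and the same inequalities show that the coefficients are integers. It is null-homologous, being a limit of null-homologous measures. So $\mu=s'\in Z_+'$.

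Equation \eqref{pairing} follows by applying Lemma \ref{approximate} to both flows. It determines $s'$, so the whole sequence converges.
\end{proof}

\begin{proof}[Proof of Proposition \ref{null}]
Every element of $Z_+$ has a multiple to which Lemma \ref{limit} applies, and $Z_+$ spans $Z$. So, for each $s\in Z$, there is a unique $Gs\in Z'$ such that $\lk(F\beta,Gs)=\lk(\beta,s)$ for all but finitely many $\beta\in\cP(0)$. By uniqueness, $G$ is linear, it agrees with $F$ on $\cP(0)$, and the same construction for $F^{-1}$ gives its inverse. Moreover, $GZ_+=Z_+'$.

We next show that $G$ comes from a bijection of orbits. A \emph{face} of $Z_+$ is a subcone which contains $s_1,s_2\in Z_+$ whenever it contains $s_1+s_2$. A face contains every element of $Z_+$ which is supported in the union of the supports of its members. So each proper face lies in one of the faces
\[
I_\delta=\{s\in Z_+:s_\delta=0\},\qquad\delta\in\cP.
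\]
None of these contains another, so they are exactly the maximal proper faces. Hence there is a bijection $\widehat F:\cP\to\cP'$ with $GI_\delta=I'_{\widehat F\delta}$. Since $I_\delta$ spans the hyperplane $s_\delta=0$ in $Z$, there are numbers $\tau_\delta>0$ such that
\[
Gs=\sum_\delta\tau_\delta s_\delta\,\widehat F\delta\qquad\text{for all }s\in Z.
\]
In particular, $\widehat F$ extends $F$. Let $s$ be the sum of $\delta$ and a different orbit in the opposite integral homology class. By Lemma \ref{limit}, $Gs$ is integral, so $\tau_\delta$ is an integer. By symmetry, $1/\tau_\delta$ is also an integer, and so $\tau_\delta=1$. Thus the linear extension of $\widehat F$ maps $Z$ onto $Z'$.

Finally, let $r$ and $s$ be disjoint cycles to which Lemma \ref{limit} applies, and let $\zeta_N/t_N\to s$. For large $N$, the orbit $\zeta_N$ is disjoint from $r$, and so $F\zeta_N$ is disjoint from $Gr$. By \eqref{pairing} and Lemmas \ref{approximate} and \ref{limit},
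\[
\lk(r,s)=\lim_{N\to\infty}\frac{\lk(r,\zeta_N)}{t_N}=\lim_{N\to\infty}\frac{\lk(Gr,F\zeta_N)}{t_N}=\lk(Gr,Gs).
\]
By bilinearity, the same holds for all disjoint $r,s\in Z$.
\end{proof}

This completes the proofs of Theorem \ref{main} and Corollary \ref{spheres}.

\begin{remark}
It is not enough to know the linking numbers modulo $2$. Take a transitive Anosov flow on an integral homology sphere, and join two periodic orbits by an edge if their linking number is odd. By McMullen's Chebotarev theorem \cite{Mc}, given finitely many orbits, there is another with any prescribed parities of linking with them. This property characterises the countable random graph, so all such flows give isomorphic graphs.
\end{remark}

\begin{remark}
Corollary \ref{knots} depends on the infinite family as a whole. Ghrist and Kin \cite{GK} show that, for every fibred two-bridge knot which is not a torus knot, the closed orbits of the suspension flow realise every link type. So these knots cannot be told apart by the links formed by finitely many orbits.
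\end{remark}

\begin{remark}
On a real homology $3$-sphere, linking numbers extend to a quadratic form on invariant measures \cite{Gh}, whose value at an invariant volume is the helicity. Its values on equilibrium states are the limits computed in \cite{CS}. We do not know whether this form, on the abstract cone of invariant measures, determines the flow. Our proof makes essential use of knowing which measures are periodic orbits.
\end{remark}

\end{document}
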